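# A short proof of the termination of fourfold flips

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moraga and Chen–Tsakanikas proved that every sequence of flips of a pseudo-effective log canonical fourfold terminates. We give a short proof that allows real coefficients and does not need pseudo-effectivity. It rests on one statement, valid in all dimensions and proved by a direct count: if the log discrepancies of a sequence of birational klt pairs are non-decreasing, then for each $c\le 2$ the set of divisors of log discrepancy $c$ is eventually constant.

## 1. Introduction

Let $(X,B)$ be a projective log canonical (lc) fourfold with real boundary, over an algebraically closed field of characteristic zero. Moraga [Mo, Theorem 1] proved that if $K_X+B$ is pseudo-effective, then every sequence of $(K_X+B)$-flips terminates. This is a special case of the following.

**Theorem A.** *Let $(X_0,B_0)$ be an lc pair of dimension at most $4$ with real boundary, over an algebraically closed field of characteristic zero. There is no infinite sequence of diagrams*
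$$X_i\xrightarrow{\ f_i\ }Z_i\xleftarrow{\ f_i^+\ }X_{i+1}\qquad(i\ge0)$$
*of projective birational morphisms of normal quasi-projective varieties such that:*

- *$f_i$ is not an isomorphism, and $f_i^+$ is small (possibly an isomorphism);*
- *$B_{i+1}$ is the birational transform of $B_i$;*
- *$-(K_{X_i}+B_i)$ and $K_{X_{i+1}}+B_{i+1}$ are $\mathbb R$-Cartier and ample over $Z_i$.*

Flips and divisorial contractions are diagrams of this kind, so every minimal model program (MMP) for $(X_0,B_0)$ terminates. In the pseudo-effective case it cannot end with a Mori fibre space, which gives [Mo, Theorem 2]. Section 6 gives the version for generalized pairs, which contains [Mo, Theorem 4.4].

### Previous proofs

For real coefficients, the known proofs are those of Moraga and of Chen–Tsakanikas [CT]; see also [HM]. They follow Birkar's strategy [Bi]. They need minimal models in dimension four, generalized pairs, the ACC for generalized lc thresholds [BZ], and a separate proof of termination for generalized threefold pairs. One could instead feed Birkar's argument with the recently announced log abundance theorem [O3], a much deeper input. Hashizume [Ha] proves termination in all dimensions for projective klt pairs with $B$ or $K_X+B$ big.

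For rational coefficients, a preprint of OpenAI [O1] proves termination for projective lc fourfolds without pseudo-effectivity, and [O2] treats generalized pairs on Kähler fourfolds. These papers develop Shokurov's difficulty method, following [KMM], [F1] and [AHK]. The proof in [O1] joins successive terminalizations by chains of flips. It defines a weighted difficulty, corrected by cycle ranks of normalized boundary components, and shows that it is monotone along the chains. It bounds the difficulty below by estimating the branches of the boundary with mixed Hodge theory. It also quotes the ACC for surface minimal log discrepancies, the lower-dimensional log MMP and special termination.

### What is new

We deduce Theorem A from a statement that involves no flips and no condition on coefficients. Call two varieties *models* of each other if a third variety maps to both by projective birational morphisms. Models have the same divisors over them.

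**Theorem B.** *Let $(X_i,B_i)$, $i\ge0$, be complex quasi-projective klt pairs of any dimension that are models of one another. Suppose their log discrepancy functions satisfy $A_0\le A_1\le\cdots$. Let $I=(0,c)$ or $I=(0,c]$ with $c\le2$. Then the set*
$$\mathcal D_i=\{E: A_i(E)\in I\}$$
*is independent of $i$ for $i\gg0$.*

The proof compares two terminal models directly, however far apart they lie in the sequence, by an exact sequence in Borel–Moore homology (Lemma 3.1). This gives three simplifications.

1. The lemma applies to the boundary itself. We need no difficulty function, normalizations, branch estimate, Hodge weights or intermediate flips.
2. The lemma also applies to the whole variety. Flipping and flipped loci are therefore treated together, without the usual count of surface classes.
3. Theorem B also yields the lower-dimensional termination needed for lc pairs, so no termination theorem is quoted.

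To my knowledge, Theorem B is new. So are its consequence that klt flips terminate in codimension two in every dimension (Proposition 5.3), and Theorem A for real coefficients without pseudo-effectivity.

Several ingredients are not new, though all are proved here. The use of the decomposition theorem to isolate points of codimension three, and the construction of divisors over such points in Lemma 3.2, appear in [O1]. Echoes come from [F1] and [AHK]. For Lemma 5.1 compare [KMM, Lemma 5-1-17] and [O1, Lemma 2.1], and for Lemma 5.2 compare [O2]. The use of quasi-flips with DCC coefficients and the induction in Proposition 5.4 follow Shokurov's special termination [Sh], [F2], [Mo].

### Results quoted

Besides textbook material [KM], we use the following.

**(Q1)** [BCHM, Corollary 1.4.3]. Given a klt pair and a finite set of exceptional divisors of log discrepancy at most $1$, some projective birational morphism with $\mathbb Q$-factorial source extracts exactly these divisors.

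**(Q2)** [F3, Theorem 10.4], [BCHM, Corollary 1.4.1]. Every lc pair has a projective crepant $\mathbb Q$-factorial dlt modification. The steps of a relative MMP for a $\mathbb Q$-factorial dlt pair exist and produce $\mathbb Q$-factorial dlt pairs.

**(Q3)** Adjunction [F2, Proposition 3.9.2], [K+, Chapter 16]. If $(X,B)$ is dlt and $S$ is a component of $\lfloor B\rfloor$, then $S$ is normal and $(K_X+B)|_S=K_S+B_S$ with $(S,B_S)$ dlt. If the coefficients of $B$ lie in a DCC set $\Lambda$, those of $B_S$ lie in a DCC set depending only on $\Lambda$.

**(Q4)** The decomposition theorem [BBD], [dCM]. Let $IC_Y$ be the intersection complex of a complex variety $Y$, normalized to be $\mathbb Q$ in degree $0$ on $Y_{\rm reg}$. For any projective resolution $\pi\colon W\to Y$ there is a map $IC_Y\to R\pi_*\mathbb Q_W$ which is the identity where $\pi$ is an isomorphism. Recall that $IC_Y$ is built by extending successively across the strata of codimension $d=1,2,\dots$ by $\tau_{\le d-1}Rj_*$ [GM, §3].

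**(Q5)** Artin approximation [Ar, Theorem 3.5]. Let $W\to Y$ be proper and $z\in Y$ a closed point. Given a line bundle on the formal completion of $W$ along $W_z$, there are an étale neighbourhood $V$ of $z$ and a line bundle on $W\times_YV$ with the same restriction to $W_z$.

## 2. Conventions and echoes

A sequence as in Theorem A is defined over a countable algebraically closed field, which embeds in $\mathbb C$. The hypotheses are unaffected by extensions of algebraically closed fields, so we work over $\mathbb C$.

Varieties are normal and quasi-projective, and $n$ denotes the dimension. Boundaries are effective. Points are scheme points, and the centre of a divisor is a point. An open subset is *big* if its complement has codimension at least two. We write $A(E)$ for the log discrepancy. A klt pair is *terminal* if $A(E)>1$ for every exceptional $E$.

For a klt pair, $A$ has a positive lower bound, and only finitely many exceptional divisors have $A\le1$ [KM, Proposition 2.36]. Extracting them by (Q1) gives a *terminalization*. This is a $\mathbb Q$-factorial terminal pair $(Y,\Delta)$ with the same function $A$, and the prime divisors on $Y$ are exactly the divisors with $A\le1$. The variety $Y$ is terminal, so it is smooth in codimension two and has rational singularities [KM, 5.18, 5.22].

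Let $y$ be a smooth point of codimension two on a variety, and let $E_1(y)$ be the divisor obtained by blowing it up. If a prime divisor $S\ni y$ is smooth at $y$, its *echoes* at $y$ are $E_1=E_1(y),E_2,\dots$, where $E_{k+1}$ is obtained by blowing up the intersection of $E_k$ with the strict transform of $S$.

**Lemma 2.1.** *(a) Let $(Y,\Delta)$ be klt, with $Y$ and $\operatorname{Supp}\Delta$ smooth. The exceptional divisors with $A\le2$ all have centres $y$ of codimension two. They are:*

- *the divisors $E_1(y)$ with $y\notin\operatorname{Supp}\Delta$, for which $A=2$;*
- *the echoes $E_k$ of components $S$ of $\Delta$ with $kA(S)\le1$, for which $A=1+kA(S)$.*

*(b) If $(Y,\Delta)$ is terminal and $U\subset Y$ is a big open subset, then only finitely many divisors with $A\le2$ have centre outside $U$.*

*Proof.* (a) An exceptional divisor $E$ is reached by repeatedly blowing up its centre [KM, Lemma 2.45]. Let $F_1,\dots,F_k=E$ be the divisors obtained, and put $A(F_0)=1$. Let $d_t\ge2$ be the codimension of the $t$-th centre, and let $b_t<1$ be the multiplicity there of the strict transform of $\Delta$. For $t\ge2$ this centre lies on $F_{t-1}$. By induction the earlier exceptional divisors have negative coefficients in the crepant boundary, so
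$$A(F_t)-A(F_{t-1})\ge d_t-1-b_t>0 .$$
If $A(E)\le2$, these increments sum to at most $1$. Hence all $d_t=2$, and either $k=1$ or all $b_t>0$. If all $b_t>0$, then $E$ is an echo of a component $S$, and each increment equals $A(S)$.

(b) Take a log resolution $W\to Y$ on which the preimage of $Y\setminus U$ is a divisor and the strict transform $\Delta_W$ of $\Delta$ has smooth support. Let $E$ be as in the statement and not one of the finitely many exceptional divisors on $W$. Its centre on $W$ lies on an exceptional divisor, and these have negative crepant coefficients. So $A_{W,\Delta_W}(E)<A(E)\le2$.

By (a), $E$ is an echo at a codimension two point lying on both $\operatorname{Supp}\Delta_W$ and an exceptional divisor. There are finitely many such points, and finitely many such echoes at each. ∎

## 3. Two lemmas on terminal varieties

We use rational coefficients. The symbol $H_q$ denotes Borel–Moore homology, so $H_{2n-3}=H^3$ on a smooth variety.

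Let $Y$ be terminal. Fix an algebraic Whitney stratification with connected strata whose open stratum is $j\colon Y_{\rm reg}\hookrightarrow Y$. All other strata have codimension at least three.

Along a stratum $C$ of codimension three, $Y$ is locally homeomorphic to the product of a ball and the cone over the link, a closed connected oriented $5$-manifold. So $\mathcal H^q_C=(R^qj_*\mathbb Q)|_C$ is a local system whose stalk is $H^q$ of the link. The complex orientations give $\mathcal H^5_C=\mathbb Q$, and the cup product $\mathcal H^3_C\otimes\mathcal H^2_C\to\mathbb Q$ is a perfect pairing. For $y\in Y$ put
$$\sigma(y)=\begin{cases}1&\text{if $y$ has codimension two,}\\ \dim H^0(C,\mathcal H^3_C)&\text{if $y$ is the generic point of a stratum $C$ of codimension three,}\\ 0&\text{otherwise.}\end{cases}$$
For example, a node of a threefold has $\sigma=1$. It counts as the curve on a local small resolution.

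**Lemma 3.1.** *Let $Y$ and $Y'$ be terminal models of each other, with a common smooth open subset $U$ that is big in both. Let $T\subset Y$ and $T'\subset Y'$ be closed subsets with $T\cap U=T'\cap U$. Let $r(T\setminus U)$ be the number of codimension two points of $Y$ in $T\setminus U$. Then*
$$r(T\setminus U)\le\dim H_{2n-4}(T)+\sum_{y\in T'\setminus U}\sigma(y).$$

*Proof.* In the exact sequence
$$H_{2n-3}(T\cap U)\xrightarrow{\ \partial\ }H_{2n-4}(T\setminus U)\longrightarrow H_{2n-4}(T)$$
the middle term has dimension $r(T\setminus U)$. It therefore suffices to find $\sum_{y\in T'\setminus U}\sigma(y)$ linear conditions on $\gamma\in H_{2n-3}(T\cap U)$ that imply $\partial\gamma=0$.

Use the same long exact sequence for $T'\cap Y'_{\rm reg}$. After one condition for each codimension two point in $T'\setminus U$, the class $\gamma$ extends to $T'\cap Y'_{\rm reg}$. The extension is unique, because $H_{2n-3}$ vanishes for sets of dimension at most $n-2$. Let
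$$\eta\in H_{2n-3}(Y'_{\rm reg})=H^3(Y'_{\rm reg})$$
be its image, which depends linearly on $\gamma$.

For each stratum $C\subset Y'$ of codimension three, $\eta$ defines a section of $\mathcal H^3_C$. This section is zero if $C\not\subset T'$, since $\eta$ vanishes on $Y'_{\rm reg}\setminus T'$. Our remaining conditions are that it vanish also when $C\subset T'$.

These sections are exactly the obstruction to lifting $\eta$ to $\mathbb H^3(\tau_{\le2}Rj_*\mathbb Q)$ across the strata of codimension three. Extending across strata of codimension $d\ge4$ by $\tau_{\le d-1}Rj_*$ does not change $\mathbb H^3$. So $\eta$ lifts to $\mathbb H^3(Y',IC_{Y'})$.

Let $W$ be a common resolution of $Y$ and $Y'$ that is an isomorphism over $U$. By (Q4), $\eta|_U$ extends to $H^3(W)=H_{2n-3}(W)$. By proper push-forward it extends to $H_{2n-3}(Y)$, so its boundary in $H_{2n-4}(Y\setminus U)$ is zero. That boundary is the image of $\partial\gamma$ under the injection $H_{2n-4}(T\setminus U)\to H_{2n-4}(Y\setminus U)$. Hence $\partial\gamma=0$. ∎

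**Lemma 3.2.** *Let $(Y,\Delta)$ be a $\mathbb Q$-factorial terminal pair, $S\subset Y$ a prime divisor, and $k\ge1$ an integer with $kA(S)\le1$. Then every $y\in S$ is the centre of at least $k\sigma(y)$ divisors with $A\le1+kA(S)$.*

*Proof.* Suppose first that $y$ has codimension two. If $k=1$, take $E_1(y)$. If $k\ge2$, then $S$ has coefficient at least $\frac12$, while terminality gives $\operatorname{mult}_y\Delta<1$. So $S$ is smooth at $y$. Since $\Delta\ge(1-A(S))S$, the first $k$ echoes of $S$ at $y$ have the required property.

Now let $y$ be the generic point of a stratum $C$ of codimension three. We will find $\sigma(y)$ points of codimension two above $y$ on a small modification of an étale neighbourhood.

*Step 1. For a closed point $z\in C$, the stalk $(\mathcal H^2_C)_z$ is spanned by Chern classes of Weil divisors on étale neighbourhoods of $z$.* Here Chern classes are taken on the smooth locus.

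Let $\pi\colon W\to Y$ be a resolution that is an isomorphism over $Y_{\rm reg}$. The composite $IC_Y\to R\pi_*\mathbb Q\to Rj_*\mathbb Q$ is determined by its restriction to $Y_{\rm reg}$, so near $C$ it is the natural map $\tau_{\le2}Rj_*\mathbb Q\to Rj_*\mathbb Q$. Hence
$$H^2(W_z)=(R^2\pi_*\mathbb Q)_z\longrightarrow(\mathcal H^2_C)_z$$
is onto. Since $R^2\pi_*\mathcal O_W=0$, the exponential sequence shows that each class in $H^2(W_z,\mathbb Z)$ comes from a holomorphic line bundle near $W_z$. By GAGA on the thickenings of $W_z$ and (Q5), it also comes from a line bundle on $W\times_YV$ for an étale neighbourhood $V$ of $z$. Push a divisor of this line bundle forward to $V$.

*Step 2. There are an étale map $V\to Y$, a point $v$ over $y$ with residue field $\kappa(v)=\kappa(y)$, and $\sigma(y)$ Weil divisors on $V$ of which no nontrivial integral combination is $\mathbb Q$-Cartier at $v$.*

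Let $s\in H^0(C,\mathcal H^3_C)$. Take any étale $V\to Y$, any point $v$ over $y$, and any Weil divisor $D$ on $V$. Then $s\cup c_1(D)$ is a locally constant function on $C\times_YV$. Write $\langle s,D\rangle$ for its value on the component with generic point $v$. It vanishes if $D$ is $\mathbb Q$-Cartier at $v$.

If $s\neq0$, then Step 1 and duality give $(V,v,D)$ with $\langle s,D\rangle\ne0$. We can arrange $\kappa(v)=\kappa(y)$ by taking a norm. By [St, Tag 02LK] there is an étale neighbourhood $(V_0,v_0)$ of $y$ with $\kappa(v_0)=\kappa(y)$, together with an open set $V_1\subset V\times_YV_0$ that is finite over $V_0$ and has $(v,v_0)$ as its only point over $v_0$. Let $D_0$ be the push-forward of $D|_{V_1}$ to $V_0$, and let $d$ be the degree of the étale cover $V_1\to V_0$. Near a general point of the closure of $v_0$, the divisor $D_0$ is the sum of the germs of $D$ on the $d$ sheets. Thus $\langle s,D_0\rangle=d\langle s,D\rangle\neq0$.

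So the functionals $\langle\,\cdot\,,D\rangle$ with $\kappa(v)=\kappa(y)$ span the dual of $H^0(C,\mathcal H^3_C)$. Choose a basis among them and pass to a common connected affine neighbourhood.

*Step 3. Construction of the divisors.*

Let $g\colon\hat V\to V$ be a small $\mathbb Q$-factorialization, given by (Q1). As $g$ is small and $v$ has codimension three, $g^{-1}(v)$ has dimension at most one. The generic points $y_1,\dots,y_r$ of its curves have codimension two in $\hat V$.

We claim that $r\ge\sigma(y)$. Otherwise some nontrivial combination $D$ of the divisors of Step 2 has a strict transform $\hat D$ of degree zero on all these curves. Then $\hat D$ is numerically trivial on the fibres over general points of the closure of $v$. Also $g$ is an isomorphism over $V_{\rm reg}$. So $\hat D$ is numerically $g$-trivial after shrinking $V$ around $v$. By the relative basepoint-free theorem, $D$ is $\mathbb Q$-Cartier at $v$, a contradiction.

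The pull-back of $(Y,\Delta)$ to $\hat V$ is terminal. Since $S$ is $\mathbb Q$-Cartier, its preimage is a divisor. This divisor contains every $y_l$, and each of its components has log discrepancy $A(S)$. The codimension two case gives $kr\ge k\sigma(y)$ divisors over $V$ with centre $v$ and $A\le1+kA(S)$.

Each such divisor $F$ restricts to a divisorial valuation of $\mathbb C(Y)$ centred at $y$, given by a prime divisor $E$ on some resolution $W$ of $Y$. The étale map $W\times_YV\to W$ identifies the fibre over $v$ with the fibre over $y$. So $F$ is the unique prime divisor on $W\times_YV$ that lies over $E$ and has centre $v$. Hence $F\mapsto E$ is injective and preserves log discrepancies. ∎

## 4. Proof of Theorem B

The sets $\mathcal D_i$ decrease, so it suffices to bound $|\mathcal D_0\setminus\mathcal D_i|$ independently of $i$. We may discard finitely many terms and renumber. Let $(Y_i,\Delta_i)$ be any terminalization of $(X_i,B_i)$.

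**The case $c\le1$.** If $1\notin I$, then $\mathcal D_0$ is finite. If $I=(0,1]$, then $\mathcal D_i$ is the set of prime divisors on $Y_i$. So $Y_0\dashrightarrow Y_i$ extracts no divisor and contracts exactly $\mathcal D_0\setminus\mathcal D_i$.

The contracted divisors are linearly independent in $H^2(Y_0)$. Indeed, a relation pulls back to a divisor on a common resolution that is exceptional and numerically trivial over $Y_i$, and this is zero by the negativity lemma. Hence $|\mathcal D_0\setminus\mathcal D_i|\le\dim H^2(Y_0)$.

**The case $c>1$.** By the previous case we may assume that all $Y_i$ have the same prime divisors. For such a divisor $S$ and an integer $k\geq1$, consider the condition
$$1+kA_i(S)\in I.\tag{$*$}$$
If $S$ is not a component of $\Delta_0$, then $A_i(S)=1$ for all $i$. Among components of $\Delta_0$, only finitely many pairs $(S,k)$ satisfy $(*)$ for $i=0$, and once $(*)$ fails it fails for all larger $i$. So we may assume that $(*)$ does not depend on $i$.

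Let $T_i^k\subset Y_i$ be the closure of the union of the divisors $S$ satisfying $(*)$. It is all of $Y_i$ if $k=1$ and $2\in I$, and otherwise it is a union of components of $\Delta_i$. These sets decrease with $k$ and are empty for large $k$. For $y\in Y_i$, let $m_i(y)$ be the number of $k$ with $y\in T_i^k$.

Fix a big open set $U_0\subset Y_0$ on which $Y_0$ and $\operatorname{Supp}\Delta_0$ are smooth. Let $\nu$ be the number of elements of $\mathcal D_0$ with centre outside $U_0$. It is finite by Lemma 2.1(b).

Given $i$, choose a common big open subset $U$ of $Y_0$ and $Y_i$ with $U\subset U_0$. Then $T_0^k\cap U=T_i^k\cap U$. A divisor has its centre in $U$ on $Y_0$ if and only if it does so on $Y_i$. By Lemma 2.1(a) and the constancy of $(*)$, the sets $\mathcal D_0$ and $\mathcal D_i$ have the same elements with centre in $U$. Let $\mathcal D_0'$ and $\mathcal D_i'$ consist of their remaining elements, so that $\mathcal D_i'\subset\mathcal D_0'$.

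Lemma 2.1(a), applied on $U_0$, gives
$$|\mathcal D'_0|=\nu+\sum_{\substack{y\in U_0\setminus U\\ \operatorname{codim}y=2}}m_0(y)\ \le\ \nu+\sum_k r(T_0^k\setminus U).\tag{1}$$
Lemma 3.2, applied on $Y_i$ with $k=m_i(y)$, gives
$$|\mathcal D'_i|\ \ge\sum_{y\in Y_i\setminus U}m_i(y)\,\sigma(y)=\sum_k\ \sum_{y\in T_i^k\setminus U}\sigma(y).\tag{2}$$
Subtract, and apply Lemma 3.1 for each $k$:
$$|\mathcal D_0\setminus\mathcal D_i|=|\mathcal D_0'|-|\mathcal D_i'|\ \le\ \nu+\sum_k\dim H_{2n-4}(T_0^k).$$
The right side does not depend on $i$. ∎

## 5. Proof of Theorem A

We use a notion of flip that survives restriction to the boundary. A *step* from a pair $(X,B)$ to a pair $(X^+,B^+)$ is a diagram $X\to Z\leftarrow X^+$ of projective birational morphisms such that $-(K_X+B)$ and $K_{X^+}+B^+$ are ample over $Z$, and the log discrepancies satisfy $A\le A^+$. It is *trivial* if $A=A^+$.

**Lemma 5.1.** *For each step there is a closed set $N\subsetneq Z$, with preimages $L\subset X$ and $L^+\subset X^+$, such that:*

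1. *both morphisms are isomorphisms over $Z\setminus N$;*
2. *$A(E)<A^+(E)$ if and only if the centre of $E$ on $Z$ lies in $N$;*
3. *$\dim L+\dim L^+\ge n-1$ if the step is nontrivial.*

*Proof.* Let $\Gamma$ be the normalized graph, with projections $p$ and $q$, and put
$$G=p^*(K_X+B)-q^*(K_{X^+}+B^+).$$
Then $A^+(E)-A(E)=\operatorname{ord}_EG$, so $G\ge0$. As $-G$ is ample over $Z$, every curve in a fibre of $\Gamma\to Z$ lies in $\operatorname{Supp}G$. The fibres are connected, so each is a point or a union of curves. Hence $\operatorname{Supp}G$ is the preimage of a closed set $N$, outside which $\Gamma\to Z$ is an isomorphism. This gives the first two assertions. The third holds because $\operatorname{Supp}G\to L\times L^+$ is finite. ∎

The diagrams in Theorem A are steps by the negativity lemma, since there $G$ is exceptional over $X^+$. They are nontrivial by Lemma 5.1.

**Lemma 5.2.** *Fix $\epsilon>0$, an integer $h$ and a finite set $\Lambda\subset[0,1)$. There is a finite set $\Sigma\subset(0,2]$ with the following property. Let $(X,B)$ be a klt pair with coefficients in $\Lambda$, with $A\ge\epsilon$, and with at most $h$ exceptional divisors satisfying $A\le1$. Then every point $x\in X$ of codimension one or two is the centre of a divisor with $A\in\Sigma$.*

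*Proof.* Codimension one is clear. In codimension two, let $\tilde X\to\operatorname{Spec}\mathcal O_{X,x}$ be the minimal resolution if $x$ is singular, and the blow-up of $x$ otherwise. Let $F_l$ be the exceptional curves and $a_l=A(F_l)$. In the singular case all $a_l\le1$, so there are at most $h$ curves. In the smooth case there is one.

Compute degrees on $F_l$ over the field $H^0(F_l,\mathcal O)$. Put $e_{lm}=\deg F_m|_{F_l}\in\mathbb Z$ and $\beta_l=\deg\tilde B|_{F_l}$, where $\tilde B$ is the strict transform of $B$. The divisor $K_{\tilde X}+\tilde B+\sum(1-a_m)F_m$ has degree zero on $F_l$, so adjunction gives
$$-a_le_{ll}+\sum_{m\ne l}(1-a_m)e_{lm}+\beta_l=2-2h^1(\mathcal O_{F_l}).\tag{3}$$
The terms on the left are nonnegative and the first is positive, so the right side equals $2$. Thus $a_l\le2$, $-e_{ll}\le2/\epsilon$ and $\beta_l\le2$. As $\beta_l$ is a sum of elements of $\Lambda$, it has finitely many possible values.

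For $l\neq m$ the nonnegative integers $e_{lm}$ and $e_{ml}$ vanish together, and negative definiteness gives $e_{lm}e_{ml}<e_{ll}e_{mm}$. So there are finitely many possible matrices $(e_{lm})$. Each is invertible, so (3) leaves finitely many possibilities for the $a_l$. ∎

**Proposition 5.3.** *Consider a sequence of steps between klt pairs $(X_i,B_i)$ of any dimension, with coefficients in a DCC set. For $i\gg0$ the loci $L_i\subset X_i$ and $L_i^+\subset X_{i+1}$ have codimension at least three. If $n\le4$, all but finitely many steps are trivial.*

*Proof.* If $L_i^+$ contains a prime divisor $E$, then
$$A_0(E)\le A_i(E)<A_{i+1}(E)\le1.$$
Only finitely many $E$ have $A_0(E)<1$. For each of them, the coefficients $1-A_{i+1}(E)$ strictly decrease as $i$ runs over such indices, so by the DCC there are finitely many such indices. We may therefore assume that no $L_i^+$ contains a divisor. Then the coefficients of every $B_i$ are among those of $B_0$.

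An exceptional divisor over $X_i$ with $A_i\le1$ is either exceptional over $X_0$ with $A_0\le1$, or has been contracted and so has $A_0<1$. Thus Lemma 5.2 applies to all the pairs with a single set $\Sigma$.

Apply Theorem B to $(0,c)$ and $(0,c]$ for each $c\in\Sigma$. We may then assume that each level set $\{A_i=c\}$, $c\in\Sigma$, is independent of $i$. A point of codimension at most two in $L_i$ or $L_i^+$ would be the centre of a divisor with $A_i(E)<A_{i+1}(E)$ and with one of these two numbers in $\Sigma$. This is impossible.

Finally, a nontrivial step now satisfies $n-1\le2(n-3)$ by Lemma 5.1, that is, $n\ge5$. ∎

**Proposition 5.4.** *In a sequence of steps between dlt pairs of dimension $n\le4$ with coefficients in a DCC set, all but finitely many steps are trivial.*

*Proof.* We use induction on $n$, the case $n=0$ being clear. A component $S$ of $\lfloor B_{i+1}\rfloor$ has $0\le A_i(S)\le A_{i+1}(S)=0$. By Lemma 5.1 the step is an isomorphism at its generic point, and $S$ is also a component of $\lfloor B_i\rfloor$. So we may assume that all $\lfloor B_i\rfloor$ have the same components.

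Fix one component, with transforms $S_i\subset X_i$. By (Q3), the pairs $(S_i,B_{S_i})$ are dlt with coefficients in one DCC set. Both $S_i$ and $S_{i+1}$ map birationally to the normalization of their common image in $Z_i$, and the two ampleness conditions restrict.

Let $\tilde S$ be the normalized strict transform of $S_i$ on the graph $\Gamma$ of the $i$-th step. Its image is not contained in $\operatorname{Supp}G$. By adjunction, the pull-backs of $K_{S_i}+B_{S_i}$ and $K_{S_{i+1}}+B_{S_{i+1}}$ differ by $G|_{\tilde S}\ge0$. So we obtain a step from $(S_i,B_{S_i})$ to $(S_{i+1},B_{S_{i+1}})$. Since $\operatorname{Supp}G$ is the full preimage of $N_i$, this step is trivial exactly when the image of $S_i$ in $Z_i$ misses $N_i$.

By induction, for $i\gg0$ the set $N_i$ misses the common image of $\lfloor B_i\rfloor$ and $\lfloor B_{i+1}\rfloor$. Both morphisms are then isomorphisms near this image. Deleting it gives a sequence of steps between the klt pairs $(X_i\setminus\lfloor B_i\rfloor,B_i)$, with the same sets $N_i$. Proposition 5.3 finishes the proof. ∎

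**Proof of Theorem A.** Suppose there is an infinite sequence. By (Q2), choose a crepant $\mathbb Q$-factorial dlt modification $(Y_0,\Delta_0)\to(X_0,B_0)$. Suppose we have a crepant projective birational morphism $(Y_i,\Delta_i)\to(X_i,B_i)$ from a $\mathbb Q$-factorial dlt pair. Run any $(K_{Y_i}+\Delta_i)$-MMP over $Z_i$. It terminates by Proposition 5.4. As $Y_i\to Z_i$ is birational, it ends with a pair $(Y_{i+1},\Delta_{i+1})$ such that $K_{Y_{i+1}}+\Delta_{i+1}$ is nef over $Z_i$.

On a common resolution, the pull-back of $K_{X_i}+B_i$ equals both $P+F$ and $P^+ +F^+$. Here $P$ and $P^+$ are the pull-backs of $K_{Y_{i+1}}+\Delta_{i+1}$ and $K_{X_{i+1}}+B_{i+1}$. The divisors $F$ and $F^+$ are effective, and exceptional over $Y_{i+1}$ and $X_{i+1}$ respectively.

Both $P$ and $P^+$ are nef over $Z_i$. The negativity lemma over $Y_{i+1}$ gives $F\le F^+$, and over $X_{i+1}$ it gives $F^+\le F$. Hence $P=P^+$. Since $K_{X_{i+1}}+B_{i+1}$ is ample over $Z_i$, every curve contracted over $Y_{i+1}$ is contracted over $X_{i+1}$. So $Y_{i+1}\to X_{i+1}$ is a crepant morphism, and the construction continues.

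Each of these programs is nonempty, because $A_i\ne A_{i+1}$. Together they form an infinite sequence of nontrivial steps between dlt pairs with coefficients in a finite set. This contradicts Proposition 5.4. ∎

## 6. Generalized pairs

This section is not needed for Theorem A.

**Theorem C.** *Theorem A also holds for generalized lc pairs $(X_i,B_i+\mathbf M)$, with $K_{X_i}+B_i+\mathbf M_{X_i}$ in place of $K_{X_i}+B_i$. Here the diagrams are projective over a base $R$, and $\mathbf M\equiv_R\sum\mu_j\mathbf M_j$, where $\mu_j\ge0$ are real and each $\mathbf M_j$ is a b-Cartier divisor nef over $R$.*

*Proof.* Read $A$ as the generalized log discrepancy. The analogues of (Q1)–(Q3) are in [BZ, §4, in particular Lemma 4.5 and Proposition 4.9] and [HL, §§2–3]. In (Q3) the DCC set depends also on the $\mu_j$, and each $\mathbf M_j$ restricts to a nef b-Cartier divisor on $S$.

The last argument of Section 5 reduces the theorem to sequences of $\mathbb Q$-factorial generalized dlt pairs. For these we may replace $\mathbf M$ by $\sum\mu_j\mathbf M_j$ without changing $A$. The nef part then affects the proofs in only three places.

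1. For the finiteness statements of Section 2, choose the resolutions so that $\mathbf M$ descends to them. In Section 4, choose $U_0$ so that $\mathbf M$ descends on it. Log discrepancies over these varieties are computed from the crepant boundary alone, as before.
2. On a $\mathbb Q$-factorial variety the nef part can only lower log discrepancies, by the negativity lemma. So in Section 4 each $(Y_i,\Delta_i)$ is terminal as an ordinary pair, and Lemma 3.2 for that pair still gives (2).
3. In Lemma 5.2, add $\sum_j\mu_j\deg(\mathbf M_{j,\tilde X}|_{F_l})$ to $\beta_l$. These degrees are nonnegative integers, since the birational push-forward of a nef divisor to a regular surface is nef. So $\beta_l$ again has finitely many possible values.

These points use only that the $\mathbf M_j$ are nef over each $X_i$, which remains true after deleting $\lfloor B_i\rfloor$. The rest of the proof is unchanged. ∎
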